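\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Ditkin sets with empty interior on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a closed subset of $\R$ or $\T$ with empty interior. We prove that $E$ is a Ditkin set for the Fourier algebra if and only if $E$ is countable. This is the converse of the classical theorem of Ditkin and Shilov, and the counterpart for ordinary Ditkin sets of Rosenthal's theorem on strong Ditkin sets. It follows that no uncountable Helson or Kronecker set is a Ditkin set, and that a closed ideal of $L^1(\R)$ with nowhere dense hull has approximate units only if the hull is countable. The proof combines an average of essentially orthogonal coverings, resembling that of Bi and Sun, with a selection of points of $E$ whose integer combinations leave $E$.
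\end{abstract}

\maketitle

\section{Introduction}

Whether a Fourier transform can be cut off near its zeros at small cost depends on the structure of the zero set. Let $A(\R)$ be the algebra of functions $f(x)=\int e^{ix\xi}h(\xi)\,d\xi$ with $h\in L^1(\R)$, normed by $\|f\|_A=\|h\|_{L^1}$. For a closed set $E\subset\R$, let $I(E)$ be the ideal of functions vanishing on $E$, and $j(E)$ the ideal of functions with compact support disjoint from $E$. One would like to know for which $E$
\begin{equation}\label{D}
 \inf_{u\in j(E)}\|f-fu\|_A=0\qquad\text{for every } f\in I(E).
\end{equation}
Such sets are called \emph{Ditkin sets}, or C-sets. The definition on the circle $\T$ is the same.

The theorem of Ditkin and Shilov shows that every countable closed set is a Ditkin set; see \cite[\S\S7.2, 7.5]{Rudin}. In the other direction, \eqref{D} implies that $E$ is a set of synthesis, meaning that $j(E)$ is dense in $I(E)$, and Malliavin \cite{Malliavin} proved that synthesis can fail. We know of no other obstruction to \eqref{D} in the published literature. The relation between the two notions is a long-standing question \cite{Rudin,GM,JM}, and the examples of Mirkil \cite{Mirkil} and Atzmon \cite{Atzmon} concern other algebras.

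More is known under a uniformity assumption. Following Wik \cite{Wik}, call $E$ a \emph{strong} Ditkin set if one sequence in $j(E)$ realizes \eqref{D} for all $f$. Rosenthal \cite{Rosenthal} proved that a nowhere dense strong Ditkin set belongs to the coset ring of the discrete line, so it is finite if it is compact. Such a sequence is uniformly bounded as a sequence of operators on $I(E)$. No bound of this kind is available in \eqref{D}, where $u$ may depend on $f$.

\subsection{Statement of the main result}
We determine all Ditkin sets with empty interior.

\begin{theorem}\label{thm:main}
A closed nowhere dense subset of $\R$ or $\T$ is a Ditkin set if and only if it is countable.
\end{theorem}

The new implication is a special case of the following local statement, in which $u$ is only required to vanish on $E$.

\begin{theorem}\label{thm:local}
Let $E\subset\R$ be closed, and suppose that $E\cap I$ is uncountable and nowhere dense for some open interval $I$. Then there are $f\in\overline{j(E)}$, supported in $\overline I$, and $c>0$ such that
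\[
 \|f-fu\|_A\ge c\qquad\text{for all } u\in I(E).
\]
\end{theorem}

No metric or arithmetic hypothesis is made on $E$. The assumption of empty interior cannot be dropped from Theorem \ref{thm:main}, since intervals are Ditkin sets. For a general Ditkin set, Theorem \ref{thm:local} shows that $E\setminus\overline{\operatorname{int}E}$ is countable. We do not classify the Ditkin sets with interior.

The analytic idea has a parallel in the work of Bi and Sun \cite{BiSun} on $L^p$ functions with Fourier support on Parsell--Vinogradov manifolds. They cover the manifold by boxes in many directions and average the resulting cutoffs. Each cutoff equals $1$ on the manifold, while coverings in different directions overlap little away from it, so the average is much better than any single cutoff. We apply a similar device to the large spectrum $X$ of a measure carried by $E$. We cover $X$ by flats in many directions. Each covering moves the measure off $E$, and the average over all directions changes its Fourier transform only slightly; see Proposition \ref{prop:avg}. The averages are level measures of a function of norm at most one. As in \cite{Malliavin}, we then differentiate with respect to the level.

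This construction takes place in a free abelian group whose generators stand for points of $E$. The second ingredient is that every perfect nowhere dense set contains points whose nontrivial integer combinations fall outside the set; see Theorem \ref{thm:free}. Its proof uses Freiman's theorem and a convexity argument from the theory of balancing games \cite{Barany}.

\subsection{Helson sets and approximate units}
A compact set $E$ is a \emph{Helson set} if every continuous function on $E$ extends to an element of $A(\R)$. Helson sets have empty interior. They include the Kronecker sets, which can be perfect, and all of whose closed subsets are sets of synthesis by a theorem of Varopoulos \cite{Varopoulos}. Lau and \"Ulger \cite{LU} stated that Helson sets of synthesis are Ditkin sets; as far as we know, that paper was later retracted. Theorem \ref{thm:main} shows that the statement fails for every uncountable Helson set of synthesis.

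\begin{corollary}
A Helson set in $\R$ is a Ditkin set if and only if it is countable. All closed subsets of a closed set $E\subset\R$ are Ditkin sets if and only if $E$ is countable.
\end{corollary}

The second assertion holds because an uncountable closed set contains a perfect nowhere dense set.

A closed ideal $\mathcal I\subset A(\R)$ has \emph{approximate units} if $f\in\overline{f\mathcal I}$ for every $f\in\mathcal I$. If $E$ is the common zero set, or hull, of $\mathcal I$, then $\overline{j(E)}\subset\mathcal I\subset I(E)$. Theorem \ref{thm:local} and the Ditkin--Shilov theorem therefore give the following.

\begin{corollary}
A closed ideal of $A(\R)\cong L^1(\R)$ with nowhere dense hull has approximate units if and only if its hull is countable.
\end{corollary}

\section{Construction of the averaging operators}\label{sec:avg}

Let $Y$ be a finite set. We call the elements of $\Z^Y$ \emph{words}, and identify the basis vectors with the elements of $Y$, called \emph{letters}. Write $|w|=\sum_y|w_y|$. A map $\pi:Y'\to Y$ extends to a homomorphism $\Z^{Y'}\to\Z^Y$, and $|\pi w|\le|w|$.

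We regard $\T$ as the unit circle in $\mathbb C$, and put $\gamma^w=\prod_y\gamma_y^{w_y}$ for $\gamma\in\T^Y$. Let $\M(Y)$ be the space of finitely supported complex measures on $\Z^Y$, with
\[
 \widehat T(\gamma)=\sum_wT(w)\gamma^w,\qquad \|T\|=\sup_{\gamma\in\T^Y}|\widehat T(\gamma)|.
\]
If $g(w)=\int\gamma^w\,d\nu(\gamma)$ for a complex measure $\nu$ on $\T^Y$, let $\|g\|_B$ be the total variation of $\nu$. This norm is submultiplicative, and the indicator of a coset of a subgroup has norm $1$. If $g$ is finitely supported, then $\|g\|_B=\int_{\T^Y}|\widehat g|$.

\begin{proposition}\label{prop:avg}
Let $Y$ be a finite set and let $0<s<t\le\frac12$ be rational. There are a finite set $Y'=Y\times\Omega$ with projection $\pi:Y'\to Y$, a function $g$ on $\Z^{Y'}$ with
\[
 \|g\|_B\le1,\qquad g=0\ \text{ on } Y',
\]
and linear maps $\Phi_0,\Phi_s,\Phi_t:\M(Y)\to\M(Y')$ with the following properties.
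\begin{itemize}
\item[(i)] If $w\in\supp\Phi_\tau T$, then $g(w)=\tau$ and $\pi w\in\supp T$.
\item[(ii)] In operator norm,
\[
 \|\Phi_0\|\le1+s,\qquad \|\Phi_t-\Phi_0\|\le3t,\qquad
 \Big\|\frac{\Phi_t-\Phi_0}{t}-\frac{\Phi_s-\Phi_0}{s}\Big\|\le5t.
\]
\item[(iii)] If $\mu,\mu'$ are the uniform probability measures on $Y,Y'$, then $\|\Phi_s\mu-\mu'\|\le3s$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $Q=32|Y|s^{-2}$. Choose an even integer $m\ge2Q^2$ with $sm,tm\in\Z$. Then choose an integer $q\ge2m$ with
\[
 \varepsilon:=\frac{Q}{q-1}\le\frac{s^2}{4}.
\]
Let $\zeta$ be a primitive $q$-th root of unity, and write $\Z_q=\Z/q\Z$.

\smallskip
\emph{Step 1: the function $g$.}
Let $\Omega=(\Z_q\setminus\{0\})^m$. Let $\lambda:\Z^{Y'}\to\Z_q^m$ be the homomorphism that sends the letter $(y,\omega)$ to $\omega$. Define
\[
 g(w)=\frac1m\,\big|\{i:\lambda_i(w)=0\}\big|.
\]
This is an average of indicators of subgroups, so $\|g\|_B\le1$. It vanishes on letters.

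\smallskip
\emph{Step 2: the large spectrum.}
For $\gamma\in\T^{Y'}$ put
\[
 z_y(\gamma)=\frac1{|\Omega|}\sum_{\omega\in\Omega}\gamma_{y,\omega},\qquad
 X=\big\{\gamma:\max_y|z_y(\gamma)|>s/4\big\}.
\]
For $a\in\Z_q^m$ let $\chi_a\in\T^{Y'}$ have coordinates $\zeta^{a\cdot\omega}$, so that $\chi_a^w=\zeta^{a\cdot\lambda(w)}$. Parseval's identity on $\Z_q^m$ gives
\[
 \sum_a|z_y(\gamma\chi_a)|^2=\frac{q^m}{|\Omega|}=\Big(1-\frac1q\Big)^{-m}\le2.
\]
Hence $X_\gamma=\{a:\gamma\chi_a\in X\}$ has at most $Q$ elements.

Any two elements of $X_\gamma$ differ in some coordinate, and $Q^2\le m/2$. So there is a set $J\subset\{1,\dots,m\}$ of size $m/2$ such that the elements of $X_\gamma$ have distinct restrictions to $J$. Let $J(\gamma)$ be the first such set in a fixed ordering. It is a Borel function of $\gamma$. Since $X_{\gamma\chi_a}=X_\gamma-a$, we have $J(\gamma\chi_a)=J(\gamma)$.

The torus $\T^Y$ acts on $\T^{Y'}$ by $(\theta\gamma)_{y,\omega}=\theta_y\gamma_{y,\omega}$. Then $z_y(\theta\gamma)=\theta_yz_y(\gamma)$, so $X_\gamma$ and $J(\gamma)$ are invariant under this action.

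\smallskip
\emph{Step 3: the average.}
Let $\tau\in\{0,s,t\}$ and $|J|=m/2$. Choose a set $S$ of size $\tau m$ uniformly among the subsets of the complement of $J$. Then choose $b\in\Z_q^m$ uniformly among the vectors with $\{i:b_i=0\}=S$. Put
\[
 K_{\tau,J}(a)=\mathbb E\,\zeta^{-a\cdot b}.
\]
For $T\in\M(Y)$, let $\widetilde T$ be the extension of $\widehat T$ to the closed unit polydisc that is harmonic in each variable. Then $|\widetilde T|\le\|T\|$. With $z=(z_y)_{y\in Y}$, define
\begin{equation}\label{G}
 G_\tau T(\gamma)=\sum_{a\in X_\gamma}K_{\tau,J(\gamma)}(a)\,\widetilde T\big(z(\gamma\chi_a)\big).
\end{equation}

We locate the Fourier coefficients of this bounded function. If $T$ is the unit mass at a word $w_0$, then $G_\tau T(\theta\gamma)=\theta^{w_0}G_\tau T(\gamma)$. Since $(\theta\gamma)^w=\theta^{\pi w}\gamma^w$, the coefficient of $\gamma^w$ vanishes unless $\pi w=w_0$. By linearity, in general it vanishes unless $\pi w\in\supp T$.

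Next, let $U_J(\gamma)=\widetilde T(z(\gamma))$ if $\gamma\in X$ and $J(\gamma)=J$, and let $U_J(\gamma)=0$ otherwise. Then
\[
 G_\tau T(\gamma)=\sum_J\sum_{a\in\Z_q^m}K_{\tau,J}(a)\,U_J(\gamma\chi_a).
\]
The inner sum multiplies the coefficient of $\gamma^w$ in $U_J$ by
\[
 \sum_aK_{\tau,J}(a)\zeta^{a\cdot\lambda(w)}=q^m\,\mathbb P\big(b=\lambda(w)\big).
\]
This is zero unless $g(w)=\tau$.

\smallskip
\emph{Step 4: essential orthogonality.}
Given $S$, the mean of $\zeta^{-a\cdot b}$ is $1$ if $\supp a\subset S$, and has modulus at most $1/(q-1)$ otherwise. The probability that $\supp a\subset S$ is zero if $\supp a$ meets $J$. Otherwise it is
\[
 p_\tau(d)=\binom{\tau m}{d}\Big/\binom{m/2}{d},\qquad d=|\supp a|.
\]
Note that
\begin{equation}\label{p}
 p_\tau(0)=1,\qquad p_\tau(1)=2\tau,\qquad 0\le p_\tau(d)\le(2\tau)^d\quad(d\ge1).
\end{equation}

Fix $\gamma$ and suppose $\|T\|\le1$. The sum \eqref{G} has at most $Q$ terms, and at most one $a\in X_\gamma$ vanishes on $J(\gamma)$. Therefore
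\begin{equation}\label{one}
 \big|G_\tau T(\gamma)-p_\tau(d)\,\alpha\big|\le\varepsilon,\qquad\tau\in\{0,s,t\},
\end{equation}
where $d\ge0$ and $|\alpha|\le1$ do not depend on $\tau$. If $\gamma\in X$, then $d=0$ and $\alpha=\widetilde T(z(\gamma))$. If $\gamma\notin X$, we may take $d\ge1$, with $\alpha=0$ when there is no such $a$.

The quotient $(p_\tau(d)-p_0(d))/\tau$ is the same for $\tau=s$ and $\tau=t$ if $d\le1$, and it lies in $[0,4t]$ if $d\ge2$. So \eqref{p} and \eqref{one} give, at every $\gamma$,
\begin{gather*}
 |G_0T|\le1+\varepsilon\le1+s,\qquad |G_tT-G_0T|\le2t+2\varepsilon\le3t,\\
 \Big|\frac{G_tT-G_0T}t-\frac{G_sT-G_0T}s\Big|\le4t+\frac{4\varepsilon}s\le5t.
\end{gather*}
For $T=\mu$ we have $\widetilde T(z(\gamma))=\widehat{\mu'}(\gamma)$, which has modulus at most $s/4$ outside $X$. Hence
\[
 |G_s\mu-\widehat{\mu'}|\le2s+\frac s4+\varepsilon\le\frac{5s}2.
\]

Finally, let $\widehat{\Phi_\tau T}$ be the convolution of $G_\tau T$ with a fixed product Fej\'er kernel on $\T^{Y'}$. This produces trigonometric polynomials, creates no new frequencies and does not increase supremum norms. If the order of the kernel is large, it changes $\widehat{\mu'}$ by at most $s/2$. Thus (i)--(iii) hold.
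\end{proof}

\begin{rem}
Up to a small error, each $S$ spreads $X$ into a union of flats parallel to the coordinate directions in $S$. All these coverings contain $X$, whereas a point outside $X$ lies in at most a proportion $2\tau$ of them. This resembles the overlap estimate for rotated boxes in \cite{BiSun}. Discarding the directions in $J$ makes flats through different points of $X$ disjoint, so the main term in \eqref{one} does not involve $Q$.
\end{rem}

\section{Integer combinations that leave the set}\label{sec:free}

Throughout this section, $P\subset\R$ is a nonempty compact perfect nowhere dense set, and $L\ge2$ is an integer. A \emph{portion} is a nonempty compact relatively open subset of $P$. Portions are perfect, they form a basis for the topology of $P$, and a portion $V$ has positive distance from $P\setminus V$.

\begin{theorem}\label{thm:free}
Let $\pi:Y'\to Y$ be a surjection of finite sets, let $\phi:\Z^Y\to\R$ be a homomorphism with $\phi(Y)\subset P$, and let $\rho>0$. There is a homomorphism $\phi':\Z^{Y'}\to\R$ such that
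\[
 \phi'(y)\in P,\qquad|\phi'(y)-\phi(\pi y)|<\rho\qquad(y\in Y'),
\]
and
\begin{equation}\label{free}
 \phi'(w)\notin P\qquad\text{whenever}\quad|w|\le L,\quad\pi w\in Y,\quad w\notin Y'.
\end{equation}
\end{theorem}

The proof rests on two lemmas. Call $(x,x')\in P^2$ an \emph{ordinary pair} if
\[
 (1-n)x+nx'\notin P\qquad\text{for all integers } n\ne0,1\text{ with }|n|\le L.
\]
Ordinary pairs form an open subset of $P^2$ that misses the diagonal.

\begin{lemma}\label{lem:pair}
Every portion contains an ordinary pair.
\end{lemma}

\begin{lemma}\label{lem:lonely}
Let $V$ be a portion, and let $D\subset\R\setminus\{0\}$ be compact and perfect. Let $D_V$ be the set of $d\in D$ such that every $x\in V$ satisfies $x+nd\in V$ for some integer $n$ with $0<|n|\le L$. Then $D_V$ is closed and nowhere dense in $D$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:free}}
Suppose that $\pi=\pi_1\circ\pi_2$ and that the theorem holds for both factors. Apply it to $\pi_1$ with radius $\rho/2$, and then to $\pi_2$ with a much smaller radius. Let $w$ be as in \eqref{free}. If $\pi_2w$ is a letter, the second application gives $\phi'(w)\notin P$. If not, the first application places the image of $\pi_2w$ outside $P$, and a small enough second radius keeps $\phi'(w)$ outside $P$. The case of a bijection is trivial. So we may assume that $\pi$ identifies exactly two letters $y_0,y_1$.

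For each $y\in Y'\setminus\{y_0,y_1\}$ choose a portion $V_y$ within distance $\rho$ of $\phi(\pi y)$. By Lemma \ref{lem:pair} there are ordinary pairs arbitrarily close to $\phi(\pi y_0)$. So we can choose $x_0\in P$ and a portion $U$, both within distance $\rho$ of $\phi(\pi y_0)$, such that $(x_0,x)$ is ordinary for all $x\in U$, and such that $D=U-x_0$ satisfies
\[
 L\max_{d\in D}|d|<\min_y\dist(V_y,P\setminus V_y).
\]
By Lemma \ref{lem:lonely}, some $d\in D$ lies in none of the sets $D_{V_y}$. Thus there are points $x_y\in V_y$ with $x_y+nd\notin V_y$ for $0<|n|\le L$. By the last display, $x_y+nd\notin P$ for these $n$.

Put $\phi'(y_0)=x_0$, $\phi'(y_1)=x_0+d$ and $\phi'(y)=x_y$. A word as in \eqref{free} has the form $y+n(y_1-y_0)$ with $y\ne y_1$ and $0<|n|\le L$, where $n\ne1$ if $y=y_0$. Each such word is mapped outside $P$. \qed

\subsection{Points without neighbours}
\begin{proof}[Proof of Lemma \ref{lem:lonely}]
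The set $D_V$ is closed by compactness. Suppose that it contains a nonempty relatively open subset $O$ of $D$. Fix $x_0\in V$ and $d_1\in O$. Put
\[
 \epsilon_1=d_1,\qquad\eta_1=\operatorname{diam}V,\qquad C_1=2\eta_1/|\epsilon_1|,
\]
and fix an integer $M>2C_1$. We choose $d_2,\dots,d_M\in O$ with $\epsilon_j=d_j-d_{j-1}\neq0$, together with numbers $\eta_j>0$ and $C_j=2\eta_j/|\epsilon_j|$.

Given the choices up to $j<M$, let
\[
 \Sigma_j=\Big\{x_0+\sum_{i\le j}s_i\epsilon_i:\ s_i\in\Z,\ |s_i|\le C_i+L\Big\}.
\]
The set $V-\Sigma_j$ is closed and nowhere dense. So there are $0<\eta_{j+1}\le\eta_j$ and $\kappa_j>0$ such that
\begin{equation}\label{gap}
 r\notin V-\Sigma_j\qquad\text{whenever}\quad\eta_{j+1}\le|r|\le\eta_{j+1}+\kappa_j.
\end{equation}
Since $O$ has no isolated points, we can take all later $\epsilon_i$ so small that $L\sum_{i>j}|\epsilon_i|<\kappa_j$.

For $k\in\Z^M$ write
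\[
 s_j(k)=\sum_{i\ge j}k_i,\qquad r_j(k)=\sum_{i\ge j}s_i(k)\epsilon_i,\qquad
 x(k)=x_0+\sum_ik_id_i=x_0+r_1(k),
\]
with $r_{M+1}=0$. A \emph{step} changes one coordinate of $k$ by at most $L$. Let $Z$ be the set of $k$ that can be reached from $0$ by steps while keeping $x(k)\in V$.

We claim that $|r_j(k)|\le\eta_j$ for all $k\in Z$ and $j\le M$. This holds for $k=0$. Suppose that it holds for $k$. Then $|s_j(k)\epsilon_j|=|r_j(k)-r_{j+1}(k)|\le2\eta_j$, so $|s_j(k)|\le C_j$. Let $k'$ be one step from $k$, with $x(k')\in V$. Clearly $|r_1(k')|\le\eta_1$. Moreover $|s_i(k')|\le C_i+L$ for all $i$, so $r_{j+1}(k')\in V-\Sigma_j$ for $j<M$. Also $|r_{j+1}(k')|<\eta_{j+1}+\kappa_j$. By \eqref{gap}, $|r_{j+1}(k')|<\eta_{j+1}$, and the claim follows. In particular $Z$ is finite, and $|s_1|\le C_1$ on $Z$.

The last step is a convexity argument of the kind used by B\'ar\'any \cite{Barany}. The function
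\[
 H(\tau)=\max_{k\in Z}\sum_{i=1}^M(\tau-i)k_i
\]
is convex and piecewise linear. Its slopes are values of $s_1$, hence integers in $[-C_1,C_1]$. Let $1\le i\le M$, and let $k$ be a maximizer at $\tau=i$. Since $d_i\in D_V$, there is $k'\in Z$ that differs from $k$ exactly in the $i$-th coordinate. Then $k'$ is also a maximizer at $\tau=i$, and $s_1(k')\ne s_1(k)$. So the slope of $H$ increases by at least $1$ at each of $\tau=1,\dots,M$. This gives $M\le2C_1$, a contradiction.
\end{proof}

\subsection{Ordinary pairs}
We use two standard results, for which we refer to \cite[Chapters 2, 3 and 5]{TV}. The first combines the theorems of Balog--Szemer\'edi and Freiman.
\begin{itemize}
\item[(A)] For each $c>0$ there is $C$ with the following property. Suppose that a finite set $A\subset\Z$ has at least $c|A|^3$ solutions of $a_1-a_2=a_3-a_4$. Then there are $r\le C$, integers $a_0,\ell_1,\dots,\ell_r$, and positive integers $N_i$ with $N_1\cdots N_r\le C|A|$, such that at least $|A|/C$ elements of $A$ have the form $a_0+\sum_iv_i\ell_i$ with integers $0\le v_i<N_i$.
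\item[(B)] If $K\subset\R^d$ is an origin-symmetric convex body whose integer points span $\R^d$, then $|K\cap\Z^d|\sim_d\vol K$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem:pair}]
Suppose that the portion $V$ contains no ordinary pair.

Assume first that $V$ has positive measure, and let $V'$ be the support of Lebesgue measure restricted to $V$. Finitely many closed sets $\{(x,x'):(1-n)x+nx'\in P\}$, with $n\ne0,1$, cover $V'\times V'$. One of them has nonempty interior in $V'\times V'$. So $P\supset(1-n)U+nU'$ for some sets $U,U'$ of positive measure. By Steinhaus's theorem $P$ contains an interval, a contradiction.

Now assume that $V$ has measure zero. Choose $\eta>0$ with $L\eta<\dist(V,P\setminus V)$, and cover $V$ by finitely many compact subsets of diameter at most $\eta$. For a set $W$, let $A_\delta(W)$ be the set of $a\in\Z$ such that $[a\delta,(a+1)\delta)$ meets $W$. One of the subsets, say $W$, satisfies $|A_\delta(W)|\gtrsim|A_\delta(V)|$ along a sequence $\delta\to0$. Put $N(\rho)=|A_\rho(W)|$. The set $W$ is infinite, compact and null, so
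\begin{equation}\label{limits}
 N(\rho)\to\infty,\qquad\rho N(\rho)\to0\qquad(\rho\to0).
\end{equation}

Fix $\delta$ in the sequence and write $A=A_\delta(W)$. Let $\delta\le\rho\le1$ and $R=\rho/\delta$. Implied constants below are independent of $\delta$ and $\rho$. No pair in $W$ is ordinary, so for all $a,a'\in A$ there are integers $n\ne0,1$ and $k$, of size $O(L)$, with
\begin{equation}\label{rel}
 (1-n)a+na'+k\in A_\delta(V).
\end{equation}

\emph{Non-concentration.}
Let $I_0$ be an interval of length $R$. Let $A_0\subset A$ be $R$-separated, with $|A_0|\gtrsim N(\rho)$. Apply \eqref{rel} to all $(a,a')\in(A\cap I_0)\times A_0$. Given $n$, $k$ and the value of the left side, $a'$ lies in an interval of length at most $2R$, and $a'$ determines $a$. Hence $|A\cap I_0|\,|A_0|\lesssim|A_\delta(V)|\lesssim|A|$, which gives
\begin{equation}\label{nc}
 |A\cap I_0|\lesssim|A|/N(\rho).
\end{equation}

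\emph{Additive structure.}
One choice of $n,k$ in \eqref{rel} serves $\gtrsim|A|^2$ pairs. By Cauchy--Schwarz, the equation $(1-n)(a_1-a_2)=n(a_3-a_4)$ has $\gtrsim|A|^3$ solutions in $A$. By Cauchy--Schwarz again, so does $a_1-a_2=a_3-a_4$. Apply (A), and let $A'\subset A$ be the set of represented elements. Fix one representation $v(a)\in\Z^r$ for each $a\in A'$. Put
\[
 \ell(v)=\sum_iv_i\ell_i,\qquad B=\prod_i[-N_i,N_i],\qquad B_\rho=\{v\in B:|\ell(v)|\le R\}.
\]
We claim that
\begin{equation}\label{count}
 |B_\rho\cap\Z^r|\sim|A|/N(\rho).
\end{equation}
The set $A'$ is covered by $O(N(\rho))$ intervals of length $R$. One of them contains $\gtrsim|A|/N(\rho)$ elements of $A'$, and the differences of their representations lie in $B_\rho$. This gives the lower bound. By \eqref{nc}, $A'$ contains $\gtrsim N(\rho)$ points more than $2R$ apart. For these points the sets $v(a)+(B_\rho\cap\Z^r)$ are disjoint subsets of $2B\cap\Z^r$, which has $O(|A|)$ elements. This gives the upper bound.

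\emph{Conclusion.}
The linear span of $B_\rho\cap\Z^r$ increases with $\rho$. So $[\delta,1]$ splits into at most $r+1$ intervals, on each of which this span is a fixed subspace $\Lambda$. On such an interval, (B) applied to the lattice $\Lambda\cap\Z^r$ gives
\[
 |B_\rho\cap\Z^r|\sim\vol(B_\rho\cap\Lambda)\sim\vol(B\cap\Lambda)\min\{1,R/R_\Lambda\},
 \qquad R_\Lambda=\max_{B\cap\Lambda}|\ell|.
\]
Here volume is normalized by that lattice, and the minimum is $1$ if $R_\Lambda=0$. The second comparison follows from Brunn's concavity theorem: the sections $\{\ell=h\}$ of $B\cap\Lambda$ are largest at $h=0$, and have comparable volumes for $|h|\le R_\Lambda/2$.

Together with \eqref{count}, this splits $[\delta,1]$ into $O(1)$ intervals, on each of which either $N(\rho)$ or $\rho N(\rho)$ varies by at most a factor $C'=O(1)$. By \eqref{limits}, there is a sequence $1>\rho_1>\rho_2>\cdots$, independent of $\delta$, with
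\[
 N(\rho_{i+1})>C'N(\rho_i),\qquad\rho_{i+1}N(\rho_{i+1})<\rho_iN(\rho_i)/C'.
\]
Each of the $O(1)$ intervals contains at most one $\rho_i$. This is impossible for small $\delta$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:local}}

We first build a function and a bounded sequence of test measures in free abelian groups. Then we place the letters in $E$.

\subsection{Iteration in free groups}
The sets $Y_n$ below have the form $Y_n=Y_{n-1}\times\Omega_n$, and $Y_0$ is a single point. For $j\le n$, let $\pi_j:\Z^{Y_n}\to\Z^{Y_j}$ be the projection. We set $Y_{-1}=Y_0$ and $\pi_{-1}=\pi_0$. Let $\mu_n$ be the uniform probability measure on $Y_n$.

\begin{lemma}\label{lem:iter}
There are such sets $Y_n$, finitely supported functions $f_n$ on $\Z^{Y_n}$, and measures $T_n,\beta_n\in\M(Y_n)$, for $n\ge1$, with the following properties. Write $f^{(n)}=\sum_{j=1}^nf_j\circ\pi_j$.
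\begin{itemize}
\item[(a)] $\|f_n\|_B\le2^{1-n}$, $f_n=0$ on $Y_n$, and $\pi_{n-2}(\supp f_n)\subset Y_{n-2}$.
\item[(b)] $f^{(n)}T_n=\beta_n$, $\ \sup_n\|T_n\|<\infty$, and $\|\beta_n-\mu_n\|\to0$.
\item[(c)] $\pi_n(\supp T_{n+1})\subset\supp T_n\cup Y_n$.
\end{itemize}
\end{lemma}

\begin{proof}
We need a cutoff. If $K\subset\Z^{Y_n}$ is finite and $\pi_{n-2}K\subset Y_{n-2}$, there is a finitely supported $v$ with
\begin{equation}\label{v}
 v=1\text{ on }K,\qquad\pi_{n-2}(\supp v)\subset Y_{n-2},\qquad\|v\|_B\le2|Y_{n-2}|.
\end{equation}
Indeed, take a cube $C$ with $|K+C|\le4|C|$. The function $|C|^{-1}1_{K+C}*1_{-C}$ equals $1$ on $K$ and has norm at most $2$, by Cauchy--Schwarz and Plancherel. Multiply it by the indicator of $\pi_{n-2}^{-1}(Y_{n-2})$, which is a union of $|Y_{n-2}|$ cosets.

Put $M_n=2^n|Y_{n-2}|$. Along with (a) and $f^{(n)}T_n=\beta_n$, we maintain a rational number $h_n\ne0$ such that
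\begin{equation}\label{ind}
\begin{gathered}
 f^{(n)}=h_n\text{ on }\supp\beta_n,\qquad\pi_{n-1}(\supp\beta_n)\subset Y_{n-1},\\
 \|\beta_n-\mu_n\|\le3M_n|h_n|,\qquad M_{n+1}^2|h_n|\le2^{-n}.
\end{gathered}
\end{equation}

To start, apply Proposition \ref{prop:avg} to $Y_0$ with $s=\frac1{16}$ and $t=\frac12$, and let $Y_1=Y'$. Put
\[
 h_1=\tfrac1{32},\qquad\beta_1=\Phi_s\mu_0,\qquad T_1=\beta_1/h_1,\qquad f_1=gv/2,
\]
where $v$ is as in \eqref{v} with $K=\supp\beta_1$. Since $M_1=2$ and $M_2=4$, all the requirements hold.

Suppose that stage $n$ is complete. Put $t=M_{n+1}|h_n|\le\frac12$. The number $M_{n+2}$ is already known. Choose a rational $s\in(0,t)$ so small that
\[
 h_{n+1}:=-h_ns/t\qquad\text{satisfies}\qquad M_{n+2}^2|h_{n+1}|\le2^{-n-1}.
\]
Note that $s=M_{n+1}|h_{n+1}|\le2^{-n}$. Apply Proposition \ref{prop:avg} to $Y_n$, let $Y_{n+1}=Y'$, and define
\begin{gather*}
 \beta_{n+1}=\Phi_s\mu_n,\qquad f_{n+1}=-\frac{h_n}t\,gv,\\
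 T_{n+1}=\Phi_0T_n+\frac{(\Phi_t-\Phi_0)\beta_n}{h_n}+\frac{(\Phi_s-\Phi_0)\mu_n}{h_{n+1}}.
\end{gather*}
Here $v$ is as in \eqref{v}, at level $n+1$, with $K=\supp\Phi_t\beta_n\cup\supp\beta_{n+1}$. This choice of $K$ is allowed by \eqref{ind} and Proposition \ref{prop:avg}(i). Property (a) holds, since $\|f_{n+1}\|_B\le2|Y_{n-1}|/M_{n+1}=2^{-n}$. Property (c) holds because $\supp\beta_n\subset\supp T_n$.

The measure $S_n=T_n-\beta_n/h_n$ is carried by the zero set of $f^{(n)}$, and so is $\mu_n$. We have
\[
 T_{n+1}=\Phi_0S_n+\frac{\Phi_t\beta_n}{h_n}-\frac{\Phi_0\mu_n}{h_{n+1}}+\frac{\beta_{n+1}}{h_{n+1}}.
\]
We evaluate $f^{(n+1)}=f^{(n)}\circ\pi_n+f_{n+1}$ on the support of each term, using Proposition \ref{prop:avg}(i). On the first and third supports, both summands vanish. On the second, the summands are $h_n$ and $-h_n$. On the fourth, they are $0$ and $h_{n+1}$. Thus $f^{(n+1)}T_{n+1}=\beta_{n+1}$. By Proposition \ref{prop:avg}(iii),
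\[
 \|\beta_{n+1}-\mu_{n+1}\|\le3s=3M_{n+1}|h_{n+1}|.
\]
So \eqref{ind} holds at stage $n+1$.

It remains to bound $T_{n+1}$. Since $1/h_{n+1}=-t/(h_ns)$,
\[
 T_{n+1}-\Phi_0T_n=\frac{(\Phi_t-\Phi_0)(\beta_n-\mu_n)}{h_n}
 +\frac t{h_n}\Big(\frac{\Phi_t-\Phi_0}t-\frac{\Phi_s-\Phi_0}s\Big)\mu_n.
\]
By Proposition \ref{prop:avg}(ii) and \eqref{ind}, the norm of the right side is at most
\[
 9tM_n+\frac{5t^2}{|h_n|}\le14M_{n+1}^2|h_n|\le14\cdot2^{-n}.
\]
Hence $\|T_{n+1}\|\le(1+2^{-n})\|T_n\|+14\cdot2^{-n}$, and the norms are bounded. Finally, \eqref{ind} gives $\|\beta_n-\mu_n\|\le3\cdot2^{-n}$.
\end{proof}

\subsection{Transfer to the line}
\begin{proof}[Proof of Theorem \ref{thm:local}]
Since $E\cap I$ is nowhere dense, we may shrink $I$ so that it is bounded and its endpoints are not in $E$. By the Cantor--Bendixson theorem, $E\cap I$ is the union of a countable set and a nonempty compact perfect nowhere dense set $P$.

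Take the objects of Lemma \ref{lem:iter}. Choose increasing integers $L_n\ge2$ such that $|w|\le L_n$ on the supports of $T_n$, $f_n$ and $f_{n+1}$. Fix $\psi\in C_c^\infty(-1,1)$ with $\psi=1$ on $[-\frac12,\frac12]$. Let $\phi_0$ send the letter of $Y_0$ to a point of $P$, and put $\delta_0=\dist(P,\R\setminus I)$.

For $n\ge1$ we construct homomorphisms $\phi_n:\Z^{Y_n}\to\R$ with $\phi_n(Y_n)\subset P$, and numbers $0<\delta_n\le\delta_{n-1}/2$. They will have the following properties, where all words have length at most $L_n$.
\begin{itemize}
\item[(R1)] $|\phi_n(w)-\phi_{n-1}(\pi_{n-1}w)|\le\delta_{n-1}/4$.
\item[(R2)] If $\pi_{n-1}w\in Y_{n-1}$ and $w\notin Y_n$, then $\dist(\phi_n(w),E)>4\delta_n$.
\item[(R3)] If $w\ne w'$, then $|\phi_n(w)-\phi_n(w')|>4\delta_n$.
\item[(R4)] The function $F_n(x)=\sum_wf_n(w)\,\psi\big((x-\phi_n(w))/\delta_n\big)$ satisfies $\|F_n\|_A\le2^{2-n}\|\psi\|_A$.
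\end{itemize}

Apply Theorem \ref{thm:free} with $L=L_n$ and $\rho=\delta_{n-1}/(4L_n)$. Its conclusions define a nonempty open set of tuples in $P^{Y_n}$. Since $P$ is perfect, each equation $\phi_n(w)=a$ with $w\ne0$ defines a closed nowhere dense set of tuples. By Baire's theorem, we may therefore also arrange that $\phi_n$ is injective and that no nonzero word is mapped into the countable set $(E\cap I)\setminus P$.

Now (R1) holds. It shows that the words in (R2) are mapped into $I$, and hence outside $E$. So (R2) and (R3) hold for all small $\delta_n$. For (R4), write $\psi(x)=\int e^{ix\xi}h(\xi)\,d\xi$. Then
\[
 \|F_n\|_A=\int|h(\xi)|\,\Big|\sum_wf_n(w)e^{-i\xi\phi_n(w)/\delta_n}\Big|\,d\xi.
\]
The numbers $\phi_n(y)$, $y\in Y_n$, are rationally independent. By the Kronecker--Weyl theorem, the integral tends to $\|\psi\|_A\|f_n\|_B$ as $\delta_n\to0$. Thus (R4) also holds for small $\delta_n$.

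We check that $F_n\in j(E)$. Let $w\in\supp f_n$, so that $w\notin Y_n$. If $\pi_{n-1}w$ is a letter, then (R2) gives $\dist(\phi_n(w),E)>4\delta_n$. Otherwise $n\ge2$, and by Lemma \ref{lem:iter}(a) we may apply (R2) at level $n-1$ to $\pi_{n-1}w$. Together with (R1), this gives $\dist(\phi_n(w),E)>3\delta_{n-1}$. In both cases the bump centred at $\phi_n(w)$ misses $E$. Since $\pi_{n-2}w$ is a letter, (R1) also shows that this bump is supported in $I$. By (R4),
\[
 f=\sum_{n\ge1}F_n\in\overline{j(E)},\qquad\supp f\subset\overline I.
\]

Let $F^{(n)}=F_1+\dots+F_n$, and let $w\in\supp T_n$. By Lemma \ref{lem:iter}(c), $|\pi_jw|\le L_j$ for all $1\le j\le n$. So (R1) gives
\[
 |\phi_n(w)-\phi_j(\pi_jw)|\le\sum_{i\ge j}\delta_i/4\le\delta_j/2.
\]
By (R3), $F_j(\phi_n(w))=f_j(\pi_jw)$. Consequently
\begin{equation}\label{match}
 F^{(n)}\circ\phi_n=f^{(n)}\qquad\text{on }\supp T_n.
\end{equation}

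For $T\in\M(Y_n)$ and a function $G$ on $\R$, write $\langle T,G\rangle=\sum_wT(w)G(\phi_n(w))$. Each function $w\mapsto e^{i\xi\phi_n(w)}$ is a character of $\Z^{Y_n}$. Hence $|\langle T,G\rangle|\le\|T\|\,\|G\|_A$ for $G\in A(\R)$, and $|\langle T,1\rangle|\le\|T\|$.

Let $u\in I(E)$. Then $\langle\mu_n,1-u\rangle=1$, because $\phi_n(Y_n)\subset E$. By \eqref{match} and Lemma \ref{lem:iter}(b),
\begin{align*}
 \|T_n\|\,\|F^{(n)}-F^{(n)}u\|_A
 &\ge|\langle T_n,F^{(n)}(1-u)\rangle|=|\langle\beta_n,1-u\rangle|\\
 &\ge1-\|\beta_n-\mu_n\|\,(1+\|u\|_A).
\end{align*}
Letting $n\to\infty$ gives $\|f-fu\|_A\ge1/\sup_n\|T_n\|$. This bound does not depend on $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Countable closed sets are Ditkin sets by the Ditkin--Shilov theorem. An uncountable nowhere dense closed subset of $\R$ violates \eqref{D} by Theorem \ref{thm:local}.

For such a subset $E$ of $\T$, lift $E$ to a periodic subset of $\R$. Apply Theorem \ref{thm:local} in an interval $I$ shorter than half the period. The norms of $A(\R)$ and $A(\T)$ are equivalent on functions supported in a fixed interval shorter than the period; see \cite[\S2.7]{Rudin}. So $f$ defines an element of $A(\T)$ vanishing on $E$. Let $u\in A(\T)$ vanish on $E$. Multiply the lift of $u$ by a smooth cutoff that equals $1$ on $\overline I$ and is supported in a slightly larger interval. The result lies in $A(\R)$, vanishes on the lift of $E$, and has the same product with $f$. Hence $\|f-fu\|_{A(\T)}$ is bounded below independently of $u$.
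\end{proof}

\section*{AI Declaration}
This paper, including its proofs, was written by an AI system.

\begin{thebibliography}{99}

\bibitem{Atzmon} A. Atzmon, \emph{On the union of sets of synthesis and Ditkin's condition in regular Banach algebras}, Bull. Amer. Math. Soc. \textbf{2} (1980), 317--320.

\bibitem{Barany} I. B\'ar\'any, \emph{On a class of balancing games}, J. Combin. Theory Ser. A \textbf{26} (1979), 115--126.

\bibitem{BiSun} C. Bi and R. Sun, \emph{$L^p$ integrability of functions with Fourier support on high codimension manifolds}, arXiv:2610.39739 (2026).

\bibitem{GM} C. C. Graham and O. C. McGehee, \emph{Essays in commutative harmonic analysis}, Springer, 1979.

\bibitem{JM} J. Joseph and T. K. Muraleedharan, \emph{Some remarks on spectral synthesis sets}, Ukrainian Math. J.

\bibitem{LU} A. T.-M. Lau and A. \"Ulger, \emph{Helson sets of synthesis are Ditkin sets}, Proc. Amer. Math. Soc. \textbf{146} (2018).

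\bibitem{Malliavin} P. Malliavin, \emph{Impossibilit\'e de la synth\`ese spectrale sur les groupes ab\'eliens non compacts}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{2} (1959).

\bibitem{Mirkil} H. Mirkil, \emph{A counterexample to discrete spectral synthesis}, Compositio Math. \textbf{14} (1960), 269--273.

\bibitem{Rosenthal} H. P. Rosenthal, \emph{On the existence of approximate identities in ideals of group algebras}, Ark. Mat. \textbf{7} (1967), 185--191.

\bibitem{Rudin} W. Rudin, \emph{Fourier analysis on groups}, Interscience, 1962.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem{Varopoulos} N. Th. Varopoulos, \emph{Sur les ensembles parfaits et les s\'eries trigonom\'etriques}, C. R. Acad. Sci. Paris \textbf{260} (1965).

\bibitem{Wik} I. Wik, \emph{A strong form of spectral synthesis}, Ark. Mat. \textbf{6} (1965), 55--64.

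\end{thebibliography}

\end{document}
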